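\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Quasiregular chains and growth of distortion]{Chains of quasiregular maps and the growth of distortion on $(\S^2\times\S^2)\#(\S^2\times\S^2)$}
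\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a non-constant non-injective quasiregular self-map of $(\S^2\times\S^2)\#(\S^2\times\S^2)$ has at most $K^C$ iterates which are $K$-quasiregular, where $K\geq 2$ and $C$ is independent of the map. This is a quantitative form of Kangasniemi's theorem that the manifold is not uniformly quasiregularly elliptic.

The same bound holds for compositions of different maps, and on every closed oriented $n$-manifold whose real cohomology is not the algebra of invariants in $\wedge^*\R^n$ of a closed subgroup of $SO(n)$. We also show that, for a manifold which is not a rational homology sphere, a bound depending only on $K$ and the manifold exists if and only if the manifold is not uniformly quasiregularly elliptic.
\end{abstract}

\maketitle

\section{Introduction}

A continuous map $f$ between oriented Riemannian $n$-manifolds, $n\geq2$, is \emph{$K$-quasiregular} if it is locally in $W^{1,n}$ and $\abs{Df}^n\leq KJ_f$ almost everywhere. We write $K(f)$ for the least such $K\geq 1$. A self-map is \emph{uniformly quasiregular} if $\sup_kK(f^k)<\infty$.

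Throughout, $M$ is a closed, connected, oriented Riemannian $n$-manifold. It is \emph{quasiregularly elliptic} if it receives a non-constant quasiregular map from $\R^n$, and \emph{uniformly quasiregularly elliptic} if it has a uniformly quasiregular self-map of degree at least two. The second property implies the first \cite{MMP}. The first property is by now well understood in dimension four, through the work of Prywes \cite{Prywes}, Piergallini and Zuddas \cite{PZ}, Heikkil\"a and Pankka \cite{HP}, and Manin and Prywes \cite{MP}.

Kangasniemi \cite[Theorem 1.1]{K-formal} separated the two properties. He proved that $(\S^2\times\S^2)\#(\S^2\times\S^2)$, which is quasiregularly elliptic by Rickman \cite{Rickman-sum}, is not uniformly quasiregularly elliptic. Thus the sequence $K(f^k)$ is unbounded for every quasiregular self-map $f$ of degree at least two. His proof starts from an invariant conformal structure, whose construction uses a bound on all iterates. It therefore gives no rate of growth, and it does not exclude that $K(f^k)$ is bounded along a subsequence. Our main result addresses both points, uniformly in $f$.

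\begin{thm}\label{thm:main}
Fix a Riemannian metric on $M=(\S^2\times\S^2)\#(\S^2\times\S^2)$. There is $C>0$ such that, for every quasiregular $f\colon M\to M$ with $\deg f\geq2$ and every $K\geq2$,
\[
\#\{k\geq1: K(f^k)\leq K\}\leq K^C .
\]
In particular $K(f^k)\to\infty$, and $K(f^k)\geq k^{1/(2C)}$ for all $k$ outside a set of density zero.
\end{thm}

\subsection{Quasiregular chains}

We do not need to iterate a single map.

\begin{defn}
A \emph{$K$-chain of length $N$} on $M$ is a sequence $h_1,\dots,h_N$ of quasiregular self-maps of degree at least two such that $f_j=h_j\circ\dots\circ h_1$ is $K$-quasiregular for each $j\leq N$. We denote by $N(M,K)$ the supremum of the lengths of $K$-chains on $M$.
\end{defn}

If $\deg f\geq2$ and $f^{k_1},\dots,f^{k_N}$ are $K$-quasiregular, where $0=k_0<k_1<\dots<k_N$, then the maps $h_j=f^{k_j-k_{j-1}}$ form a $K$-chain. So $N(M,K)$ bounds the number of $K$-quasiregular iterates of every such $f$.

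We say that $H^*(M;\R)$ is an \emph{invariant algebra} if it is isomorphic, as a graded algebra, to $(\wedge^*\R^n)^G$ for some closed subgroup $G$ of $SO(n)$. The general form of Theorem \ref{thm:main} is the following.

\begin{thm}\label{thm:poly}
Suppose that $H^*(M;\R)$ is not an invariant algebra. Then there is $C=C(M)$ such that $N(M,K)\leq K^C$ for all $K\geq2$.
\end{thm}

Since $SO(n)$ acts by automorphisms of the Clifford product, $(\wedge^*\R^n)^G$ is closed under that product. Hence Theorem \ref{thm:poly} applies to every manifold which is excluded by the Clifford obstruction of \cite[Theorems 1.5 and 1.6]{K-formal}. In dimension four we get a quantitative form of \cite[Theorem 1.2]{K-formal}, which contains Theorem \ref{thm:main}.

\begin{cor}\label{cor:betti}
If $n=4$ and one of the numbers $b_2^+(M)$, $b_2^-(M)$ is not in $\{0,1,3\}$, then $N(M,K)\leq K^{C(M)}$ for all $K\geq2$.
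\end{cor}

\subsection{Manifolds with arbitrarily long chains}

If no rate is required, we can identify exactly when $N(M,K)$ is finite, apart from the case of rational homology spheres.

\begin{thm}\label{thm:finite}
Suppose that $M$ is not a rational homology sphere. Then the following are equivalent.
\begin{enumerate}
\item $N(M,K)=\infty$ for some $K$.
\item $M$ is uniformly quasiregularly elliptic.
\item There are a crystallographic group $\Gamma$ of orientation-preserving isometries of $\R^n$ and a quasiregular map $\Psi\colon\R^n\to M$ which induces a homeomorphism $\R^n/\Gamma\to M$.
\end{enumerate}
\end{thm}

Condition (1) asks only for finite chains, and chains of different lengths may be unrelated. So for given $M$ and $K$, a fixed finite number of $K$-quasiregular iterates of one map of degree at least two already forces (2) and (3).

\begin{cor}\label{cor:simply}
Let $M$ be a simply connected $4$-manifold which is not homeomorphic to $\S^4$, $\CP^2$ or $\S^2\times\S^2$. Then $N(M,K)<\infty$ for every $K$.
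\end{cor}

We do not determine the true order of growth. For the manifold of Theorem \ref{thm:main}, Remark \ref{rem:lower} gives $N(M,K)\geq c\log K$ for large $K$. We expect this lower bound to be the correct order, so that distortion grows exponentially under iteration, but we prove only the polynomial bound.

\subsection{Methods and related work}

To prove Theorem \ref{thm:poly}, we pull closed forms back by a long chain and find a range of scales at which they are nearly constant. This gives an approximate embedding of $H^*(M;\R)$ in $\wedge^*\R^n$. The averaged derivatives of one of the maps $f_j$ then supply matrices which nearly fix the embedded algebra, and whose mean nearly maps $\wedge^*\R^n$ into it. Only invariant algebras allow this.

Embeddings of cohomology by rescaling appear in \cite{Prywes,HP}. The idea of finding a gap in the frequencies of pulled-back forms by pigeonholing is taken from Berdnikov, Guth and Manin \cite{BGM}, who used it to bound degrees of Lipschitz maps. We also rely on the reverse H\"older inequality of Prywes \cite{Prywes}.

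The last part of the proof of Theorem \ref{thm:finite} follows the scheme of Martin and Mayer \cite{MM}, who combined rescaling with Liouville's theorem to recognize Latt\`es maps; see also \cite[Question 1.3]{K-bound} and \cite{LPZ}. A finite chain has no invariant conformal structure with controlled oscillation, and we replace it by a homogenized $n$-energy.

\subsection{Structure of this paper}

Sections \ref{sec:qr} and \ref{sec:avg} contain the analytic tools, and Section \ref{sec:alg} the algebraic one. Theorem \ref{thm:poly} is proved in Section \ref{sec:poly} and Theorem \ref{thm:finite} in Section \ref{sec:finite}. The four-dimensional consequences are derived in Section \ref{sec:four}.

\section{Quasiregular maps}\label{sec:qr}

In this section we fix notation and prove a higher integrability estimate with explicit dependence on $K$. We use freely the basic theory in \cite{Rickman-book,IM}. In particular, a non-constant quasiregular map is discrete and open, has positive Jacobian almost everywhere, preserves null sets in both directions, and satisfies the change of variables formula. Its branch set is closed, null, and of topological dimension at most $n-2$.

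The cohomology of a rational homology sphere is $(\wedge^*\R^n)^{SO(n)}$. We therefore assume until the end of Section \ref{sec:finite} that $M$ is not a rational homology sphere. We also assume $K\geq2$. The letter $C$ denotes constants depending only on $M$, and
\[
X\lesssim Y\quad\text{means}\quad X\leq CK^CY .
\]

\subsection{Cubes and forms}

Divide $M$ into finitely many closed cubes with disjoint interiors, each parametrized by an orientation-preserving smooth embedding of $[0,1]^n$. Such a division is obtained by cutting each simplex of a smooth triangulation into $n+1$ cubes. For a dyadic number $t=2^{-k}\leq1$, the \emph{$t$-cubes} are the dyadic subcubes of side $t$.

In these coordinates we regard forms as $\wedge^*\R^n$-valued functions, and we identify $\wedge^n\R^n$ with $\R$. We write $\abs{X}$ for the coordinate measure of a set $X$. Coordinate norms and measures are comparable to the Riemannian ones. A degree $l$ is \emph{intermediate} if $1\leq l\leq n-1$, and for a form $\alpha$ of such a degree we put $\norm{\alpha}=\norm{\alpha}_{L^{n/l}(M)}$.

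For a non-constant quasiregular $F\colon M\to M$, let $\rho_F=(\deg F)^{-1/n}$, and let $U_F\alpha=\rho_F^lF^*\alpha$ on $l$-forms. The operator $U_F$ preserves wedge products and integrals of $n$-forms. If $K(F)\lesssim1$, then
\begin{equation}\label{eq:U}
\norm{U_F\alpha}\lesssim\norm{\alpha},\qquad
\norm{U_F\tau}_{L^1}\lesssim\norm{\tau}_{L^\infty},\qquad
U_F\,d\tau=\rho_F\,dU_F\tau .
\end{equation}
The last identity holds for smooth $\tau$. It extends to uniform limits of smooth forms whose differentials converge in $\norm{\cdot}$, and $U_F$ preserves closedness.

In a $K$-chain, the map $g_j=h_N\circ\dots\circ h_{j+1}$ satisfies $g_j\circ f_j=f_N$. The chain rule gives $K(g_j)\leq K^n$.

\subsection{Higher integrability}

\begin{lemma}\label{lem:gehring}
Let $F\colon M\to M$ be non-constant and $K$-quasiregular, and let $w=J_F/\deg F$. Then $\int_Mw^{1+\delta}\leq C$ for $\delta=1/(CK^2)$.
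\end{lemma}

\begin{proof}
Let $q=n/(n+1)$. We first recall the inequality of Prywes \cite[Section 2]{Prywes}: for a $K$-quasiregular map $F$ from a Euclidean ball $2B$ to $M$,
\begin{equation}\label{eq:RH}
\avg_BJ_F\leq CK\bigl(\avg_{2B}J_F^{\,q}\bigr)^{1/q}.
\end{equation}
Take a non-zero harmonic form of intermediate degree $l$ and its Hodge dual. Moving this pair by finitely many orientation-preserving diffeomorphisms, we get closed forms with $\sum_i\alpha_i\wedge\alpha_i'\geq\vol_M$. Let $p=qn/l$ and $p'=qn/(n-l)$. By the Sobolev--Poincar\'e inequality for forms \cite{IL}, $F^*\alpha_i=d\tau_i$ on $2B$ with $\norm{\tau_i}_{L^{p^*}}\leq C\norm{F^*\alpha_i}_{L^p}$, where $1/p^*=1/p-1/n=1-1/p'$. Let $\chi\geq0$ be a standard cutoff function in $2B$ which equals $1$ on $B$, and let $r$ be the radius of $B$. Then
\[
\int\chi J_F\leq\sum_i\Bigl|\int d\chi\wedge\tau_i\wedge F^*\alpha_i'\Bigr|
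\leq\frac{CK}{r}\Bigl(\int_{2B}J_F^{\,q}\Bigr)^{1/q},
\]
which is \eqref{eq:RH}.

Now let $\lambda\geq\lambda_0$, where $\lambda_0=\lambda_0(M)$ is large. The maximal dyadic cubes on which $w$ has average greater than $\lambda$ are small, they cover almost all of $\{w>\lambda\}$, and their averages are at most $2^n\lambda$. By \eqref{eq:RH}, the maximal function of $w^q$ exceeds $(\lambda/CK)^q$ on these cubes. The weak type inequality gives
\[
\int_{\{w>\lambda\}}w\leq CK^q\lambda^{1-q}\int_{\{w>\lambda/CK\}}w^q .
\]
Multiply by $\delta\lambda^{\delta-1}$, where $\delta\leq1$, and integrate over $[\lambda_0,T]$. We obtain
\[
\int w\min(w,T)^\delta\leq\lambda_0^\delta\int w+CK^2\delta\int w\min(w,T)^\delta .
\]
Choose $\delta$ so that $CK^2\delta=1/2$, absorb the last term, and let $T\to\infty$.
\end{proof}

\section{Dyadic averages of differential forms}\label{sec:avg}

In this section we collect three facts about averaging. Let $E_t$ replace the coefficients of a form by their averages over $t$-cubes. This operator is symmetric for the pairing $\int\alpha\wedge\alpha'$.

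\begin{lemma}\label{lem:gap}
Let $t_0>\dots>t_k$ be dyadic, where $k\geq\eps^{-n}$, and let $\mathcal F$ be a family of at most $C$ forms of intermediate degrees. Then there is $i<k$ such that
$\norm{E_{t_i}\alpha-E_{t_{i+1}}\alpha}\leq C\eps\norm{\alpha}$ for all $\alpha\in\mathcal F$.
\end{lemma}

\begin{proof}
For $1<p<\infty$, the $L^p$-norms of the differences of an $L^p$-bounded martingale are summable to the power $\max(2,p)$; see \cite{Pisier}. Since $\max(2,n/l)\leq n$, we get $\sum_i\norm{E_{t_i}\alpha-E_{t_{i+1}}\alpha}^n\leq C\norm{\alpha}^n$. Normalize and sum over $\mathcal F$.
\end{proof}

\subsection{Products}

Fix a smooth function $\varphi\geq0$ with compact support in $(0,1)^n$ and integral $1$. For a $t$-cube $q$, let $\varphi_q$ be the function $\varphi$ transplanted to $q$, and put $\av{\alpha}_q=\avg_q(\varphi_q\alpha)$. For $t'\leq t$ we have
\begin{equation}\label{eq:bump}
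\abs{\av{\alpha-E_{t'}\alpha}_q}\leq C(t'/t)\avg_q\abs{\alpha}.
\end{equation}
We write $\norm{\alpha}_q$ for the $L^{n/l}$-norm with respect to the normalized measure on $q$.

\begin{lemma}\label{lem:product}
Let $q$ be a $t$-cube, $0<\gamma\leq1$ and $t'\leq\gamma^2t$. Let $\alpha_1,\dots,\alpha_k$ be closed forms on $q$ of intermediate degrees with sum $l\leq n$. Suppose that $\norm{\alpha_i}_q\leq b_i$ and $\norm{E_{t'}\alpha_i-a_i}_q\leq\gamma b_i$ for constant forms $a_i$. Put $\alpha=\alpha_1\wedge\dots\wedge\alpha_k$, $a=a_1\wedge\dots\wedge a_k$ and $b=b_1\cdots b_k$. Then
\[
\abs{\av{\alpha}_q-a}\leq C\gamma b,\qquad\text{and, if $l<n$,}\qquad
\abs{\avg_q\alpha-a}\leq C\gamma^{1/(n+1)}b .
\]
\end{lemma}

\begin{proof}
We may assume that $t=b_i=1$ and that $\gamma$ is small. Let $\tilde\alpha_i$ be the mollification of $\alpha_i$ at scale $\gamma$. At distance more than $\gamma$ from $\partial q$ we have $\norm{\tilde\alpha_i-a_i}\leq\gamma+Ct'/\gamma\leq C\gamma$. There, Cartan's homotopy formula for translations gives $\alpha_i-\tilde\alpha_i=d\tau_i$, where $\tau_i$ has norm at most $C\gamma$ in the same Lebesgue space as $\alpha_i$.

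Replace the factors $\alpha_i$ by $a_i$ one at a time, and integrate the terms with $d\tau_i$ by parts. For $\chi$ supported at distance more than $\gamma$ from $\partial q$, H\"older's inequality gives
\[
\Bigl|\int\chi(\alpha-a)\Bigr|\leq C\gamma\bigl(\norm{\chi}_{L^\infty}+\norm{\nabla\chi}_{L^\infty}\bigr).
\]
The first claim is the case $\chi=\varphi$. For the second, take $\chi=1$ outside a boundary layer of width $\sigma=\gamma^{n/(n+1)}$. The layer contributes at most $C\sigma^{1-l/n}\leq C\sigma^{1/n}$.
\end{proof}

\subsection{Smoothing}

Let $P_t=e^{-t^2\Delta}$ be the heat operator on forms, where $0<t\leq1$. It commutes with $d$, with $d^*$ and with the Hodge projections, and it is symmetric for the wedge pairing. The Hodge projections are bounded on $L^p$ for $1<p<\infty$ \cite{Scott}. We use the standard heat kernel bounds
\begin{gather*}
\norm{P_t\alpha}_{L^p}+t\norm{\nabla P_t\alpha}_{L^p}\leq C\norm{\alpha}_{L^p},\qquad
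\norm{P_t\alpha-\alpha}_{L^p}\leq Ct\norm{\alpha}_{W^{1,p}},\\
\norm{P_t\alpha}_{L^\infty}\leq Ct^{-n}\norm{\alpha}_{L^1},
\end{gather*}
where $1\leq p\leq\infty$.

\begin{lemma}\label{lem:heat}
Let $\alpha$ have intermediate degree, and let $0<\eps<1/2$.
\begin{enumerate}
\item If $t'\leq\eps^{n+1}t$ and $t''\leq\eps t'$, then
\[
\norm{P_{t'}\alpha-E_t\alpha}\leq C\eps\norm{\alpha}+C\norm{E_t\alpha-E_{t''}\alpha}.
\]
\item If $\alpha$ is closed and $L>0$, then $\alpha=P_{t'}\alpha+d\tau+e$, where
\[
\norm{\tau}_{L^\infty}\leq Ct'L,\qquad\norm{e}\leq C\norm{\alpha\mathbf 1_{\{\abs{\alpha}>L\}}},
\]
and \eqref{eq:U} applies to $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write
\[
P_{t'}\alpha-E_t\alpha=P_{t'}(1-E_{t''})\alpha+P_{t'}(E_{t''}-E_t)\alpha+(P_{t'}-1)E_t\alpha .
\]
By duality and the Poincar\'e inequality on $t''$-cubes, the first term has norm at most $C(t''/t')\norm{\alpha}$. For the third term, cut $E_t\alpha$ off in a boundary layer of width $\eps^nt$ in each $t$-cube. This changes it by at most $C\eps\norm{\alpha}$, and the result has Sobolev norm at most $C\eps^{-n}t^{-1}\norm{\alpha}$. The claim follows from the heat kernel bounds.

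(2) Let $\alpha_1=\alpha\mathbf 1_{\{\abs{\alpha}\leq L\}}$ and $\tau=\int_0^{t'^2}d^*e^{-u\Delta}\alpha_1\,du$. The integral converges uniformly, and $\norm{\tau}_{L^\infty}\leq Ct'L$. If $\Pi$ is the projection to exact forms, then $d\tau=\Pi(1-P_{t'})\alpha_1$. Since $(1-P_{t'})\alpha$ is exact, we may take $e=\Pi(1-P_{t'})(\alpha-\alpha_1)$. Truncating the integral near $u=0$ gives the smooth approximations needed for \eqref{eq:U}.
\end{proof}

\section{Invariant algebras}\label{sec:alg}

In this section we show that an algebra which is not an invariant algebra satisfies a polynomial inequality. Write $H=H^*(M;\R)$. Let $\omega_a$ be the harmonic form in the class $a$, and give $H$ the $L^2$-norm of these forms. Let $v$ be the class of $\vol_M$, and let $(a,b)=\int\omega_a\wedge\omega_b$.

\begin{defn}
A \emph{model of size $\lambda$} consists of graded linear maps $\iota\colon H\to\wedge^*\R^n$ and $V\colon\wedge^*\R^n\to H$, and a finitely supported probability measure $p$ on $GL_n(\R)$, such that $\iota(1)=1$ and
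\[
\abs{\iota},\ \abs{V},\ \abs{\iota(v)}^{-1},\ \abs{B},\ \abs{B^{-1}}\leq\lambda
\]
for all $B$ in the support of $p$. Its \emph{defect} is the maximum of the quantities
\[
\abs{\iota(ab)-\iota(a)\wedge\iota(b)},\qquad
\abs{B^*\iota(a)-\iota(a)},\qquad
\Bigl|\int B^*u\,dp(B)-\iota(Vu)\Bigr| .
\]
Here $B$ ranges over the support of $p$, and $a$, $b$, $u$ over unit vectors of intermediate degrees.
\end{defn}

\begin{lemma}\label{lem:model}
If $H$ is not an invariant algebra, then every model of size $\lambda\geq2$ has defect at least $\lambda^{-C}$.
\end{lemma}

\begin{proof}
Suppose first that some model has defect zero. Then $\iota$ is an algebra homomorphism, and it is injective by Poincar\'e duality. Let $G_1$ be the real algebraic group of all matrices which fix $\iota(H)$ pointwise. It contains the support of $p$, because $v$ is a product of classes of intermediate degrees.

By Mostow's theorems \cite{Mostow1,Mostow2}, $G_1$ is the semidirect product of its unipotent radical and a reductive group $S$. Moreover, after a linear change of coordinates, $S$ is closed under transposition, and each element of $S$ is a product $kk'$, where $k\in G=S\cap O(n)$ and $k'\in S$ is symmetric and positive definite. Since $\iota(v)\neq0$, we have $G\subset SO(n)$.

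Clearly $\iota(H)\subset(\wedge^*\R^n)^G$. Suppose that the inclusion is strict in some degree $l$, which must be intermediate. As $G$ is compact, some irreducible subquotient $Y$ of the $G_1$-module $\wedge^l\R^n/\iota(H^l)$ contains a $G$-fixed vector $z\neq0$. The unipotent radical acts trivially on $Y$, since its fixed space is non-zero and invariant. As an $S$-module, $Y$ is isomorphic to an invariant subspace of $\wedge^l\R^n$. In the resulting inner product,
\[
\langle(kk')^*z,z\rangle=\langle k'^*z,z\rangle>0 .
\]
So $\int B^*\,dp$ is non-zero on $Y$. But this operator maps $\wedge^l\R^n$ into $\iota(H^l)$, which is a contradiction. Thus $H$ is an invariant algebra.

Hence, under our hypothesis, every defect is positive. By Carath\'eodory's theorem we may restrict to measures with a fixed number of atoms, allowing weight zero. The models of size $\lambda$ then form a compact set, and both this family of sets and the defect are semialgebraic. By the Tarski--Seidenberg theorem, the least defect is a positive, non-increasing, semialgebraic function of $\lambda$. Such a function is bounded below by a negative power of $\lambda$; see \cite[Section 2.6]{BCR}.
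\end{proof}

\section{Proof of Theorem \ref{thm:poly}}\label{sec:poly}

In this section we construct a model from a long chain.

\begin{prop}\label{prop:model}
There are constants $C_0$ and $C_1$, depending only on $M$, with the following property. If $0<\eta\leq K^{-C_0}$ and $M$ has a $K$-chain of length $N\geq\eta^{-C_1}$, then there is a model of size $\lesssim1$ and defect $\lesssim\eta$.
\end{prop}

Theorem \ref{thm:poly} follows at once. Indeed, Lemma \ref{lem:model} shows that the conclusion is impossible when $\eta$ is a sufficiently large negative power of $K$.

Let $\eps\leq\eta$ be a dyadic number, comparable to a power of $\eta$ which is fixed in \eqref{eq:eps} below. We write $X\approx Y$ if $\abs{X-Y}\lesssim\eps^c$, where $c>0$ depends only on $n$ and may decrease from line to line. None of the implicit constants depends on $\eta$ or $\eps$. We use the large numbers
\[
L=2^{\eps^{-1}},\qquad L_1=2^{\eps^{-n-5}},\qquad L_2=2^{\eps^{-2n-6}},\qquad L_3=2^{\eps^{-2n-7}},
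\]
and we assume that $N\geq\eps^{-3n-8}$. Unless stated otherwise, $a,b\in H$ and $u,u'\in\wedge^*\R^n$ are unit vectors of intermediate degrees.

\subsection{A range of scales in the source}

Let $T_a=U_{f_N}\omega_a$ for all $a\in H$. The numbers $\rho_{f_j}$ decrease by a factor of at least $2^{1/n}$ at each step. If $j$ runs through the first $\eps^{-n}$ positive multiples of $3n\log_2L_3$, then the intervals $[\rho_{f_j}/L_3,\rho_{f_j}L_3]$ lie in $(0,1)$ and are separated by dyadic numbers. Lemma \ref{lem:gap} gives an index $j$ and dyadic numbers $R$, $R'$ such that, with $F=f_j$ and $\rho=\rho_F$,
\begin{equation}\label{eq:sourcegap}
R\geq L_3\rho,\qquad R'\leq\rho/L_3,\qquad\norm{E_RT_a-E_{R'}T_a}\lesssim\eps .
\end{equation}
Put $\theta_a=U_{g_j}\omega_a$, so that $T_a=U_F\theta_a$. By Lemma \ref{lem:gehring}, applied to $g_j$ with an exponent $\delta\gtrsim1$,
\begin{equation}\label{eq:tail}
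\norm{\theta_a\mathbf 1_{\{\abs{\theta_a}>L\}}}\lesssim L^{-\delta}\leq\eps .
\end{equation}

Fix a unit class $a_0$ of intermediate degree $k$. The map $a\mapsto[T_a]$ preserves the Poincar\'e pairing and has norm $\lesssim1$, so its inverse has norm $\lesssim1$. Hence $\abs{\int T_{a_0}\wedge\omega_b}\gtrsim1$ for some $b$. Since $E_{R'}\omega_b\approx\omega_b$, it follows from \eqref{eq:sourcegap} that $\norm{E_RT_{a_0}}_{L^1}\gtrsim1$. We also have $\norm{E_RT_{a_0}}\lesssim1$, where the exponent $n/k$ exceeds $1$. So $\abs{E_RT_{a_0}}\gtrsim1$ on a family of $R$-cubes of total measure $\gtrsim1$. By Chebyshev's inequality, there is a subfamily of total measure $\gtrsim1$ whose cubes $Q$ also satisfy
\[
\avg_Q\abs{T_v}\lesssim1,\qquad\norm{E_RT_a-E_{R'}T_a}_Q\lesssim\eps^{1/2}.
\]

For these cubes put $\iota_Q(a)=\av{T_a}_Q$, in all degrees. Then $\abs{\iota_Q}\lesssim1$. Lemma \ref{lem:product} gives $\iota_Q(a)\approx E_RT_a|_Q$ and $\iota_Q(a)\wedge\iota_Q(b)\approx\av{T_a\wedge T_b}_Q$. The form $\omega_a\wedge\omega_b-\omega_{ab}$ has a bounded smooth primitive, and integration by parts gives
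\[
\abs{\av{T_a\wedge T_b-T_{ab}}_Q}\lesssim\rho_{f_N}/R\leq1/L_3 .
\]
Thus $\iota_Q(a)\wedge\iota_Q(b)\approx\iota_Q(ab)$. Moreover,
\[
\iota_Q(v)\gtrsim\av{\abs{T_{a_0}}^{n/k}}_Q\geq\abs{\iota_Q(a_0)}^{n/k}\gtrsim1 .
\]

The maps $\iota_Q$ lie in a ball of radius $\lesssim1$ in a space of fixed dimension. Hence there is a union $X$ of our cubes, of measure $m\gtrsim\eta^{C}$, on which the maps $\iota_Q$ differ from each other by at most $\eta$. We now fix $\eps$ to be comparable to so large a power of $\eta$ that each of the finitely many errors of the form $CK^C\eps^c$ in this section satisfies
\begin{equation}\label{eq:eps}
CK^C\eps^c\leq\eta m^2 .
\end{equation}
This power depends only on $M$, and it determines $C_1$.

Let $\chi=\sum_{Q\subset X}\varphi_Q$, so that $\int\chi=m$, and define
\[
\iota(a)=\frac1m\int\chi T_a ,
\]
where the coefficients are integrated separately. This is the mean of the maps $\iota_Q$. Therefore $\iota(1)=1$, $\abs{\iota}\lesssim1$, $\iota(v)\gtrsim1$, and
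\begin{equation}\label{eq:iota}
\abs{\iota(ab)-\iota(a)\wedge\iota(b)}\lesssim\eta,\qquad
\abs{E_RT_a-\iota(a)}\lesssim\eta\ \text{ on }X .
\end{equation}
By Poincar\'e duality, if $C_0$ is large, then also
\begin{equation}\label{eq:inj}
\abs{\iota(a)}\gtrsim1\quad\text{for every unit vector $a$.}
\end{equation}

\subsection{A range of scales in the target}

For $u\in\wedge^l\R^n$, define a form $\Xi_u\in L^{n/l}$ by
\[
\int\Xi_u\wedge\psi=\int\chi u\wedge U_F\psi\qquad\text{for all $(n-l)$-forms $\psi\in L^{n/(n-l)}$.}
\]
By \eqref{eq:U} we have $\norm{\Xi_u}\lesssim1$. Since $\abs{\nabla\chi}\leq C/R$, we also have
\begin{equation}\label{eq:closed}
\Bigl|\int\Xi_u\wedge d\tau\Bigr|\lesssim\frac\rho R\norm{\tau}_{L^\infty}\leq\frac{\norm{\tau}_{L^\infty}}{L_3}.
\end{equation}

Apply Lemma \ref{lem:gap} to the forms $\theta_a$ and $\Xi_u$, with the scales $L_1^{-2i}$, $0\leq i\leq\eps^{-n}$. By Lemma \ref{lem:heat}(1), we get scales $t$ and $t'=t/L_1\geq1/L_2$ such that, with $P=P_{t'}$,
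\begin{equation}\label{eq:targetgap}
\norm{P\theta_a-E_t\theta_a}\lesssim\eps,\qquad\norm{P\Xi_u-E_t\Xi_u}\lesssim\eps .
\end{equation}
Put $\vartheta_a=E_t\theta_a$. By Lemma \ref{lem:heat}(2) and \eqref{eq:tail},
\begin{equation}\label{eq:decomp}
\theta_a=\vartheta_a+d\tau_a+e_a,\qquad\norm{\tau_a}_{L^\infty}\lesssim t'L,\qquad\norm{e_a}\lesssim\eps .
\end{equation}

\begin{lemma}\label{lem:pairing}
There is a graded linear map $V_0\colon\wedge^*\R^n\to H$ with $m\lesssim\abs{V_0}\lesssim m$, vanishing in degrees $0$ and $n$, such that for $u$, $u'$ of complementary degrees
\[
\int E_t\Xi_u\wedge E_t\Xi_{u'}\approx m\,u\wedge\iota(V_0u').
\]
\end{lemma}

\begin{proof}
By \eqref{eq:closed},
\[
\Bigl|\int P\Xi_u\wedge d\tau\Bigr|\lesssim\frac{\norm{P\tau}_{L^\infty}}{L_3}\lesssim\frac{L_2^n}{L_3}\norm{\tau}_{L^1}.
\]
So $\norm{dP\Xi_u}_{L^\infty}\lesssim\eps$. The closed part $\alpha_u$ in the Hodge decomposition of $P\Xi_u$ therefore satisfies $\norm{\alpha_u-P\Xi_u}\lesssim\eps$.

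The map $a\mapsto[\theta_a]$ preserves the Poincar\'e pairing, so we may define $V_0u$ by $[\theta_{V_0u}]=[\alpha_u]$. Using \eqref{eq:closed}--\eqref{eq:decomp}, we get
\[
(V_0u,b)=\int\alpha_u\wedge\theta_b\approx\int\Xi_u\wedge P\theta_b\approx\int\Xi_u\wedge\theta_b=m\,u\wedge\iota(b).
\]
Together with \eqref{eq:eps} and \eqref{eq:inj}, this gives both bounds on $\abs{V_0}$. Finally,
\[
\int E_t\Xi_u\wedge E_t\Xi_{u'}\approx\int\alpha_u\wedge\alpha_{u'}=(V_0u,V_0u')\approx m\,u\wedge\iota(V_0u').\qedhere
\]
\end{proof}

\subsection{Averaged derivatives}

Let $\beta=\rho\,DF$, regarded almost everywhere as a matrix in our coordinates. Then $U_F\psi=\beta^*(\psi\circ F)$ and $\abs{\beta}^n\lesssim\det\beta$. By Lemma \ref{lem:gehring}, $\int\abs{\beta}^{n(1+\delta)}\lesssim1$ for some $\delta\gtrsim1$.

The size of $\beta$ may vary over a range which is not polynomial in $K$. We therefore need a scale at which its averages are stable relative to their own size. Put $\kappa=L^{-2n}$. Let $s_0$ be the largest dyadic number not exceeding $L^{-5n}\rho t$, and for $0\leq i\leq\eps^{-n-3}$ let
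\[
s_i=s_0L^{-i},\qquad w_i=E_{s_i}(\abs{\beta}^n+\kappa).
\]
By Jensen's inequality, $\int\log w_i$ is non-increasing in $i$, and its total decrease is $\lesssim1/\eps$. Split the indices into $\eps^{-3}$ consecutive blocks of $\eps^{-n}$ steps. In one block the decrease is $\lesssim\eps^2$.

Let $w$ be the first function $w_i$ of this block. For any other $w_i$ in the block, $z=w_i/w$ has mean $1$, so $\int(z-1-\log z)\lesssim\eps^2$. Since $(\sqrt z-1)^2\leq z-1-\log z$, we obtain $\int\abs{z-1}\lesssim\eps$. Next apply Lemma \ref{lem:gap} within the block to the rows of $w^{-1/n}\beta$, whose norms are at most $C$. We get scales $s$ and $s'=s/L$ with
\begin{equation}\label{eq:relative}
\int\Bigl|\frac{E_{s'}(\abs{\beta}^n+\kappa)}{w}-1\Bigr|\lesssim\eps,\qquad
\int\frac{\abs{E_s\beta-E_{s'}\beta}^n}{w}\lesssim\eps^n .
\end{equation}
By construction,
\begin{equation}\label{eq:scales}
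L^2\rho t'\leq s\leq L^{-5n}\rho t,\qquad LR'\leq s\leq R/L .
\end{equation}

For an $s$-cube $q$, let $w_q$ be the value of $w$ on $q$, and let $A_q=\avg_q\beta$.

\begin{lemma}\label{lem:good}
There is a family $\cG$ of $s$-cubes in $X$, covering all of $X$ except a set of measure $\lesssim\eps^c$, such that each $q\in\cG$ has the following properties.
\begin{enumerate}
\item $F(q)$ lies in the interior of a single $t$-cube $\hat q$.
\item $w_q/2\leq\avg_q\abs{\beta}^n\leq2w_q$ and $\det A_q\gtrsim w_q$.
\item $\abs{\avg_q\beta^*u-A_q^*u}\lesssim\eps^cw_q^{l/n}$ for $u$ of intermediate degree $l$.
\item $\abs{A_q^*\vartheta_a(\hat q)-\iota(a)}\lesssim\eta$.
\end{enumerate}
Moreover, if $\psi$ has intermediate degree $l$ and is constant on $t$-cubes, then
\begin{equation}\label{eq:sum}
\sum_{q\in\cG}\abs{q}\,w_q^{l/n}\abs{\psi(\hat q)}\lesssim\norm{\psi}.
\end{equation}
\end{lemma}

\begin{proof}
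We discard cubes several times, each time of total measure $\lesssim\eps^c$. By \eqref{eq:relative}, we may first assume that
\begin{equation}\label{eq:local}
\avg_q\Bigl|\frac{E_{s'}(\abs{\beta}^n+\kappa)}{w_q}-1\Bigr|\leq\eps^{1/2},\qquad
\avg_q\abs{E_{s'}\beta-A_q}^n\leq\eps^{n/2}w_q .
\end{equation}

Let $Y$ be the union of the cubes $q\subset X$ with $\avg_q\abs{\beta}^n<L\kappa$. We have $\abs{E_RT_{a_0}}\gtrsim1$ on $X$ and $\norm{E_sT_{a_0}-E_RT_{a_0}}\lesssim\eps$. Hence, by \eqref{eq:tail} and a change of variables,
\[
\abs{Y}\lesssim\eps+\int_Y\abs{\theta_{a_0}\circ F}^{n/k}\abs{\beta}^n\lesssim\eps+L^n\cdot L\kappa\lesssim\eps .
\]
We discard $Y$. The first half of (2) now follows from \eqref{eq:local}.

Next discard the cubes with $\avg_q\abs{\beta}^{n(1+\delta)}>L$. For the others, Morrey's inequality, whose constant is $O(1/\delta)$, gives
\[
\diam F(q)\lesssim Ls/\rho\leq L^{1-5n}t .
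\]
If such a set $F(q)$ meets the boundary of a $t$-cube, then it lies in a fixed neighborhood of these boundaries, of measure $\lesssim L^{1-5n}$. By a change of variables, the integral of $\abs{\beta}^n$ over all such cubes $q$ is $\lesssim L^{1-5n}$. Their total measure is thus $\lesssim L^{1-5n}/(L\kappa)\leq\eps$. Discarding them gives (1).

By (1), the rows of $\beta$ are closed $1$-forms on $q$. Lemma \ref{lem:product} and \eqref{eq:local} give (3), and also
\begin{equation}\label{eq:minors}
\abs{\av{\beta^*u}_q-A_q^*u}\lesssim\eps^cw_q^{l/n}\qquad\text{for unit $u$ of any degree $1\leq l\leq n$.}
\end{equation}
By \eqref{eq:bump} and \eqref{eq:local}, $\av{\det\beta}_q\gtrsim\av{\abs{\beta}^n}_q\gtrsim w_q$. So \eqref{eq:minors} with $l=n$ completes (2).

By (1) and (2),
\[
\sum_q\abs{q}\,w_q\abs{\psi(\hat q)}^{n/l}\lesssim\int\abs{\psi\circ F}^{n/l}\det\beta=\norm{\psi}^{n/l},
\]
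and H\"older's inequality gives \eqref{eq:sum}.

For (4), apply $U_F$ to \eqref{eq:decomp}, and consider the sums $\sum_q\abs{q}\,\abs{\av{\,\cdot\,}_q}$. The term $U_Fe_a$ contributes $\lesssim\eps$. After integration by parts, the term $U_Fd\tau_a$ contributes $\lesssim(\rho/s)t'L\leq1/L$, by \eqref{eq:scales}. Using \eqref{eq:minors} and \eqref{eq:sum} for the term $U_F\vartheta_a$, we conclude that
\[
\sum_q\abs{q}\,\bigl|\av{T_a}_q-A_q^*\vartheta_a(\hat q)\bigr|\lesssim\eps^c .
\]
On the other hand, \eqref{eq:bump}, \eqref{eq:sourcegap} and \eqref{eq:scales} give $\sum_q\abs{q}\,\abs{\av{T_a-E_RT_a}_q}\lesssim\eps$. After one more use of Chebyshev's inequality, (4) follows from \eqref{eq:iota}.
\end{proof}

\subsection{Construction of the model}

\begin{proof}[Proof of Proposition \ref{prop:model}]
For $q,q'\in\cG$ with $\hat q=\hat q'$, put $B_{qq'}=A_{q'}^{-1}A_q$. By Lemma \ref{lem:good}(2), we have $\abs{A_q}\lesssim w_q^{1/n}$ and $\abs{A_q^{-1}}\lesssim w_q^{-1/n}$. By Lemma \ref{lem:good}(4) and \eqref{eq:inj},
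\[
1\lesssim w_q^{k/n}\abs{\vartheta_{a_0}(\hat q)}\lesssim1 .
\]
The same holds for $q'$, so $w_q\lesssim w_{q'}\lesssim w_q$. Using (4) again, we get
\begin{equation}\label{eq:B}
\abs{B_{qq'}},\ \abs{B_{qq'}^{-1}}\lesssim1,\qquad\abs{B_{qq'}^*\iota(a)-\iota(a)}\lesssim\eta .
\end{equation}

Let $\chi_q$ be the value of $\chi$ at the center of $q$, so that $\abs{\chi-\chi_q}\leq C/L$ on $q$. Define a form $\zeta_u$, constant on each $t$-cube $I$, by
\[
\zeta_u|_I=\frac1{\abs{I}}\sum_{q\in\cG,\ \hat q=I}\chi_q\abs{q}\,(\det A_q)\,(A_q^{-1})^*u .
\]
Let $\psi$ have degree complementary to that of $u$, be constant on $t$-cubes, and satisfy $\norm{\psi}\leq1$. Then
\[
\int E_t\Xi_u\wedge\psi=\int\chi u\wedge U_F\psi\approx\sum_{q\in\cG}\chi_q\abs{q}\,u\wedge A_q^*\psi(\hat q)=\int\zeta_u\wedge\psi .
\]
Here the discarded cubes are estimated by H\"older's inequality and \eqref{eq:U}, and the cubes of $\cG$ by Lemma \ref{lem:good}(3) and \eqref{eq:sum}. By duality, $\norm{E_t\Xi_u-\zeta_u}\lesssim\eps^c$.

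For $u$, $u'$ of complementary degrees, the definition of $\zeta_u$ gives
\[
\int\zeta_u\wedge\zeta_{u'}=\sum_{\hat q=\hat q'}p_{qq'}\,u\wedge B_{qq'}^*u',\qquad
p_{qq'}=\frac{\chi_q\chi_{q'}\abs{q}\abs{q'}\det A_{q'}}{\abs{\hat q}}\geq0 .
\]
Comparing with Lemma \ref{lem:pairing}, we obtain
\begin{equation}\label{eq:final}
\sum p_{qq'}B_{qq'}^*u'\approx m\,\iota(V_0u').
\end{equation}
By \eqref{eq:inj} and Lemma \ref{lem:pairing}, the right side has norm $\gtrsim m^2$ for some $u'$. So \eqref{eq:eps} and \eqref{eq:B} show that $Z=\sum p_{qq'}\gtrsim m^2$.

Let $p$ give mass $p_{qq'}/Z$ to $B_{qq'}$, and let $V=mV_0/Z$. Then $(\iota,V,p)$ is a model of size $\lesssim1$. Its defect is $\lesssim\eta$ by \eqref{eq:iota}, \eqref{eq:B}, \eqref{eq:final} and \eqref{eq:eps}.
\end{proof}

\section{Proof of Theorem \ref{thm:finite}}\label{sec:finite}

In this section $K$ is fixed, and constants may depend on it. The implication (2)$\Rightarrow$(1) is immediate.

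For (3)$\Rightarrow$(2), let $k$ be the order of the point group of $\Gamma$. Averaging over the point group, we may choose the origin so that $k\gamma(0)$ lies in the translation lattice for each $\gamma\in\Gamma$. Then $A(y)=(k+1)y$ satisfies $A\Gamma A^{-1}\subset\Gamma$. By the Latt\`es construction \cite[Theorem 2.3]{AKP}, the equation $f\circ\Psi=\Psi\circ A$ defines a uniformly quasiregular map $f$, whose degree is $(k+1)^n$.

It remains to prove (1)$\Rightarrow$(3). If $n=2$, then $M$ is a torus by the Riemann--Hurwitz formula, and (3) follows from uniformization. Assume that $n\geq3$ and that $K$-chains of every length exist.

\subsection{Rescaling}

For a $K$-chain of length $N$, put
\[
W(x,\xi)=\abs{\xi\,Df_N(x)^{-1}}^nJ_{f_N}(x),
\]
where $\xi$ is a covector and we use cube coordinates in the source. This function is convex and $n$-homogeneous in $\xi$, and $C^{-1}\abs{\xi}^n\leq W\leq C\abs{\xi}^n$. If a local quasiconformal map $\phi$ satisfies $f_j\circ\phi=f_j$ for some $j\leq N$, then $f_N\circ\phi=f_N$, and so
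\begin{equation}\label{eq:Winv}
W(x,\xi\,D\phi(x))=W(\phi(x),\xi)\,J_\phi(x)\quad\text{almost everywhere.}
\end{equation}

For a cube $Q$, let
\[
\mu(Q,\xi)=\inf\bigl\{\avg_QW(x,\xi+\nabla\psi):\psi\in W^{1,n}_0(Q)\bigr\},
\]
and let $\mu_t(\cdot,\xi)$ be the function with this value on each $t$-cube. Gluing test functions shows that $0\leq\mu_t\leq E_t\mu_{t'}$ for $t'<t$. Hence
\[
\norm{\mu_{t'}-\mu_t}_{L^2}^2\leq\norm{\mu_{t'}}_{L^2}^2-\norm{\mu_t}_{L^2}^2\leq C\abs{\xi}^{2n}.
\]

Let $\xi_1,\xi_2,\dots$ be a dense sequence of covectors, and fix an integer $\nu$. For a sufficiently long chain, the pigeonhole principle gives a map $F=f_j$ and a dyadic number $r\in(\rho_F/2,\rho_F]$ with $2^\nu r\leq1/\nu$ for which the following holds. Outside a set of measure $1/\nu$, each $2^\nu r$-cube $Q$ satisfies
\begin{equation}\label{eq:cell}
\abs{\mu(Q',\xi_i)-\mu(Q,\xi_i)}\leq1/\nu
\end{equation}
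for all $i\leq\nu$ and all dyadic subcubes $Q'$ of side at least $2^{-\nu}r$.

Let $w=J_F/\deg F$. The points $x$ with
\begin{equation}\label{eq:ahlfors}
C^{-1}\sigma^n\leq\int_{B(x,\sigma)}w\leq C\sigma^n\qquad\text{for all }\sigma\leq\diam M
\end{equation}
carry at least half of the mass of $w$, if $C$ is large. Indeed, by Vitali's covering lemma, the lower bound fails on a set of small mass. By the maximal inequality, the upper bound fails on a set of small measure, which has small mass by Lemma \ref{lem:gehring}. By the same lemma, the measure of the set of points satisfying \eqref{eq:ahlfors} is bounded below.

For large $\nu$, we can thus choose such a point $x$ in a cube $Q$ satisfying \eqref{eq:cell}, at distance at least $2^{\nu/2}r$ from $\partial Q$. Let $x_0$ be a vertex of the $r$-cube containing $x$, and put
\[
\Psi_\nu(y)=F(x_0+ry),\qquad W_\nu(y,\xi)=W(x_0+ry,\xi).
\]
The domains of these maps exhaust $\R^n$. By \eqref{eq:ahlfors}, \eqref{eq:RH} and Gehring's lemma, the maps $\Psi_\nu$ are locally bounded in $W^{1,p}$ for some $p>n$. A subsequence converges locally uniformly to a quasiregular map $\Psi\colon\R^n\to M$. Jacobians converge weakly, so
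\begin{equation}\label{eq:growth}
C^{-1}R^n\leq\int_{B(0,R)}J_\Psi\leq CR^n\qquad\text{for all large $R$.}
\end{equation}

Pass to a further subsequence such that, on every bounded open set, the functionals $\int W_\nu(y,\nabla\psi)$ $\Gamma$-converge in $L^n$ to a functional $\int W_\infty(y,\nabla\psi)$. The integrand $W_\infty$ is convex and $n$-homogeneous with the same bounds, and the Dirichlet minima on cubes converge \cite[Chapters 20 and 21]{DalMaso}. By \eqref{eq:cell}, the limits of these normalized minima are the same for all dyadic cubes. An integrand is recovered almost everywhere from its minima on shrinking cubes \cite{DMM}. Hence $W_\infty(y,\xi)=W_\infty(\xi)$ is independent of $y$, and $W_\infty^{1/n}$ is a norm.

\subsection{Symmetries of the limit}

Suppose that $\Psi(y_1)=\Psi(y_2)$, where neither point is in the branch set $B_\Psi$. Let $\phi$ be the local homeomorphism with $\phi(y_1)=y_2$ and $\Psi\circ\phi=\Psi$. By stability of the local degree, $\Psi_\nu$ is injective on fixed neighborhoods of $y_1$ and $y_2$ for large $\nu$. So near $y_1$, the map $\phi$ is a uniform limit of uniformly quasiconformal maps $\phi_\nu$ with $\Psi_\nu\circ\phi_\nu=\Psi_\nu$.

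Let $D$ be a small ball near $y_1$, and let $D'$ be a small open neighborhood of $\phi(\overline D)$. Choose $\psi_\nu\to\xi\cdot y$ in $L^n(D')$ with $\int_{D'}W_\nu(y,\nabla\psi_\nu)\to W_\infty(\xi)\abs{D'}$. After truncation, these functions are uniformly bounded. The Jacobians of the maps $\phi_\nu^{-1}$ are locally equi-integrable, so $\psi_\nu\circ\phi_\nu\to\xi\cdot\phi$ in $L^n(D)$. By \eqref{eq:Winv} and $\Gamma$-convergence,
\[
\int_DW_\infty(\xi\,D\phi)\leq W_\infty(\xi)\abs{D'}.
\]
Shrinking first $D'$ and then $D$, we get $W_\infty(\xi\,D\phi)\leq W_\infty(\xi)J_\phi$ almost everywhere, for all $\xi$.

Thus $J_\phi^{-1/n}D\phi$ preserves volume and maps the convex body $\{W_\infty\leq1\}$ into itself. It therefore preserves this body and its John ellipsoid. After one linear change of variables in $\R^n$, every such $\phi$ is $1$-quasiconformal. By Liouville's theorem \cite{IM}, it is the restriction of a M\"obius map, which we also call $\phi$.

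The identity $\Psi\circ\phi=\Psi$ extends to all of $\R^n\setminus\phi^{-1}(\infty)$. Indeed, the open set
\[
\Omega=\R^n\setminus\bigl(B_\Psi\cup\phi^{-1}(B_\Psi\cup\{\infty\})\bigr)
\]
is connected and dense. Consider the open subset of $\Omega$ where the identity holds locally. At a limit point $y\in\Omega$ of this subset we have $\Psi(y)=\Psi(\phi(y))$. The corresponding local map is M\"obius and agrees with $\phi$ on an open set, so it equals $\phi$. The subset is therefore also closed in $\Omega$.

If $\phi(\infty)\neq\infty$, then $J_\Psi$ is integrable near $\infty$, contrary to \eqref{eq:growth}. So $\phi$ is a similarity. It is an isometry, since otherwise an orbit of $\phi$ would accumulate at the fixed point, while the fibers of $\Psi$ are discrete.

Let $\Gamma$ be the group of orientation-preserving isometries $\gamma$ with $\Psi\circ\gamma=\Psi$. It is discrete, and we have shown that it acts transitively on each fiber over $M\setminus\Psi(B_\Psi)$. Since $\Psi$ is open and $\Psi(B_\Psi)$ is null, the induced map $\R^n/\Gamma\to M$ is open and injective.

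By \cite[Theorem 3.2.8]{Wolf}, a subgroup of finite index in $\Gamma$ acts cocompactly by translations on an affine subspace, of dimension $k$ say. Projecting to this subspace, we see that for $R\geq1$ each orbit has at most $CR^k$ points in $B(0,R)$. Hence $\int_{B(0,R)}J_\Psi\leq CR^k$, and \eqref{eq:growth} forces $k=n$. So $\Gamma$ is crystallographic. The image of $\R^n/\Gamma$ is then open and compact, and hence it is all of $M$. This proves (3). \qed

\section{Consequences in dimension four}\label{sec:four}

In this section we prove the remaining statements of the introduction. Let $\wedge^2\R^4=\wedge^+\oplus\wedge^-$ be the splitting into self-dual and anti-self-dual forms. The group $SO(4)$ acts on each summand through $SO(3)$.

\begin{proof}[Proof of Corollary \ref{cor:betti} and Theorem \ref{thm:main}]
Suppose that $H^*(M;\R)\cong(\wedge^*\R^4)^G$. The wedge product is positive definite on $\wedge^+$ and negative definite on $\wedge^-$. So $b_2^+$ and $b_2^-$ are, in some order, the dimensions of $(\wedge^+)^G$ and $(\wedge^-)^G$. An element of $SO(3)$ which fixes a plane pointwise is trivial, so these dimensions lie in $\{0,1,3\}$. Corollary \ref{cor:betti} now follows from Theorem \ref{thm:poly}.

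The manifold of Theorem \ref{thm:main} has $b_2^+=b_2^-=2$, which gives the bound on the number of iterates. With $K=x^{1/(2C)}$, this bound shows that for large $x$ at most $\sqrt x$ integers $k\leq x$ satisfy $K(f^k)<k^{1/(2C)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:simply}]
Suppose that $M$ is simply connected and $N(M,K)=\infty$. If $b_2\leq1$, then $M$ is homeomorphic to $\S^4$ or $\CP^2$ by Freedman's classification \cite{Freedman}. Otherwise Theorem \ref{thm:finite} gives $M\cong\R^4/\Gamma$.

Since the quotient is a $4$-manifold, the point stabilizers of $\Gamma$ are generated by rotations about affine $2$-planes \cite[Theorem A]{Lange}. Since it is simply connected, $\Gamma$ is generated by its point stabilizers \cite{Armstrong}. A rotation by an angle $\theta$ in the plane with unit bivector $\pi=\pi^++\pi^-$ acts on $\wedge^\pm$ as the rotation by $\theta$ about $\pi^\pm$.

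Now $H^2(M;\R)$ is the space of invariants of the point group in $\wedge^2\R^4$. So $b_2\geq2$ is possible only if all the $\pi^+$ are parallel and all the $\pi^-$ are parallel. Then every rotation in $\Gamma$ acts in one of two fixed orthogonal planes, and $\Gamma$ splits as a product. Hence $M$ is a product of two simply connected closed surfaces, that is, $M\cong\S^2\times\S^2$.
\end{proof}

\begin{rem}\label{rem:lower}
The manifold $M$ of Theorem \ref{thm:main} does have quasiregular self-maps of degree greater than one. Let $\sigma\colon\S^2\to\S^2$ be a piecewise linear suspension of the double cover of the circle, and let $D$ be the northern hemisphere. Then $\sigma\times\sigma$ restricts to a branched self-cover of the closure of $(\S^2\times\S^2)\setminus(D\times D)$. The double of this manifold is $M$, so we get a piecewise linear branched cover $f\colon M\to M$ of degree four, which is quasiregular. Since $K(f^k)\leq K(f)^k$, we have $N(M,K)\geq c\log K$ for large $K$.
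\end{rem}

\begin{rem}
With the same $M$, Theorem \ref{thm:poly} applies to $M\times\T^{n-4}$ for every $n\geq4$. Indeed, suppose that the cohomology of this product is $(\wedge^*\R^n)^G$. Then $G$ fixes an $(n-4)$-dimensional subspace pointwise. Dividing by the ideal generated by the classes of degree one gives $H^*(M;\R)\cong(\wedge^*\R^4)^G$, which we have excluded.
\end{rem}

\end{document}
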